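\documentclass{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1.4in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\norm}[1]{\|{#1}\|}
\newcommand{\jb}[1]{\langle{#1}\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathfrak{A}}

\title{Locality and infinite-volume dynamics for lattice fermions with Coulomb interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Lieb-Robinson bound, uniform in the volume and valid for all times, for lattice fermions interacting through the unscreened Coulomb potential in three dimensions. Earlier bounds of this kind require the potential to decay faster than $|x|^{-3}$. Combining the bound with a stability estimate, we construct the infinite-volume dynamics, both in equilibrium at any temperature, zero included, and out of equilibrium for translation invariant quasi-free initial states. The proofs carry over to the Heisenberg equations the second-order argument used by Holding and Miot \cite{HM} for the Vlasov-Poisson system.
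\end{abstract}

\section{Introduction}
This article is concerned with the propagation of perturbations and with the thermodynamic limit for charged fermions on a finite lattice $\Lambda$ of dimension $d$. The evolution is given by
\begin{equation}\label{eq:H}
\begin{cases}
\displaystyle \tau_t(A)=e^{itH}Ae^{-itH},\qquad H=H_0+W,\\[2pt]
\displaystyle W=\frac12\sum_{x,y\in\Lambda}V(x-y)\,n_xn_y+\sum_{x\in\Lambda}u_xn_x.
\end{cases}
\end{equation}
Here $n_x$ is the number of particles at $x$, $u$ is a real external potential, and $H_0$ is any finite-range Hamiltonian that conserves the number of particles, for instance that of the Hubbard model. The case we have in mind is the Coulomb interaction: $d=3$ and $V(x)\sim1/|x|$.

\medskip

For short-range interactions, the infinite-volume dynamics was constructed by Robinson \cite{Rob}, and Lieb and Robinson \cite{LR} showed that $[\tau_t(A),B]$ is small, uniformly in $\Lambda$, when $A$ and $B$ are far apart. Both results extend to interactions decaying like $|x|^{-\alpha}$ with $\alpha>d$ \cite{HK,NOS}; see \cite{NSY} for fermions, and \cite{KS,Tran} for the shape of the light cone. For general interactions with $\alpha<d$, quasi-locality breaks down \cite{EWMK}, and the known bounds are useful only up to times of order $|\Lambda|^{\alpha/d-1}\ln|\Lambda|$ \cite{SWK,Guo}. In the Coulomb case this is $|\Lambda|^{-2/3}\ln|\Lambda|$, which vanishes in the thermodynamic limit. Better bounds are available when all the terms of the Hamiltonian commute \cite{LW}, which leaves out the hopping. There are also bounds on particle transport that are insensitive to $W$ \cite{FLS}, but these do not control signals carried by the force.

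The thermodynamic limit of the free energy of Coulomb systems has been understood since \cite{LL,LN}. For the time evolution, convergence in norm is not to be expected. Dubin and Sewell \cite{DS}, and later Morchio and Strocchi \cite{MS} with Coulomb systems in view, developed frameworks in which convergence in a suitable class of states is taken as a hypothesis. To our knowledge, both this convergence and a volume-independent Lieb-Robinson bound have remained open for the three-dimensional Coulomb interaction, even on a lattice.

In Theorems \ref{thm:LR} and \ref{thm:limit} below we prove both for lattice systems. The method comes from kinetic theory. The force field in the Vlasov-Poisson system misses being Lipschitz by a logarithm, since the second derivatives of the Coulomb potential are of size $|x|^{-d}$. Holding and Miot \cite{HM}, building on \cite{Miot}, used the fact that the characteristics solve a second-order equation, so that only the square root of this logarithm enters the stability estimate. We show that the Heisenberg equations for \eqref{eq:H} have the same structure. A hopping term responds to the potential difference across it, and that potential difference responds to the other hopping terms through second differences of $V$. The long-range kernel is therefore of size $|x|^{-d}$, and it always comes with two time integrations.

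\medskip

The thermodynamic limit requires the long-wavelength part of the electric field to be small in the states considered. In the last part of the paper we verify this condition for Gibbs states, ground states and quasi-free states (Proposition \ref{prop:adm}).

\subsection{Main results}
\subsubsection{Preliminary definitions on observables, potentials and states}

\paragraph{Observables.} The set $\Lambda$ is either a finite subset of $\Z^d$ or a torus $\T_L=(\Z/L\Z)^d$. We write $|x|$ for the graph distance to the origin in $\Z^d$ or $\T_L$, $\jb{x}=1+|x|$, and $\nabla_if(x)=f(x+e_i)-f(x)$. Each site carries $\nu$ fermionic modes $c_{x,\sigma}$, and $n_x=\sum_{\sigma=1}^\nu c_{x,\sigma}^*c_{x,\sigma}$.

\begin{definition}[Observable]
An observable on a finite set $X$ is a polynomial in $c_{x,\sigma},c^*_{x,\sigma}$, $x\in X$, which commutes with $\sum_{x\in X}n_x$. We denote by $\A$ the norm closure of the observables on finite subsets of $\Z^3$, and we call the latter local.
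\end{definition}

Observables are even, so an observable on $X$ commutes with $c_{y,\sigma}$ and $c^*_{y,\sigma}$ for $y\notin X$. Throughout, $V$ is real and even, and $H_0=\sum_{z\in\Lambda}b_z$, where $b_z$ is a self-adjoint observable on the ball of radius $\ell$ around $z$ and $\norm{b_z}\le J$.

\paragraph{The periodic Coulomb system.} For the thermodynamic limit we take $d=3$, $\Lambda=\T_L$ with $L$ large compared to $\ell$, $u=0$, and we let $b_z$ be the translates of a fixed $b_0$. Let $e(p)=\sum_i(2-2\cos p_i)$ be the symbol of $-\Delta$.

\begin{definition}[Coulomb and Yukawa potentials]
The Coulomb potential $V$ and the Yukawa potential $V^R$ of range $R\in[1,L]$ are the functions on $\T_L$ with Fourier coefficients
\begin{equation*}
\widehat V(p)=\frac{4\pi}{e(p)}\quad(p\ne0),\qquad\widehat V(0)=0,\qquad\widehat{V^R}(p)=\frac{4\pi}{e(p)+R^{-2}}.
\end{equation*}
We denote the corresponding evolutions \eqref{eq:H} by $\tau^L_t$ and $\tau^{R,L}_t$.
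\end{definition}

Removing the zero mode amounts to adding a uniform neutralising background. For fixed $R$ the Yukawa potential on $\Z^3$ decays exponentially, so it defines a strongly continuous group $\tau^{R,\infty}_t$ of automorphisms of $\A$ \cite{NSY}.

\paragraph{States.} For a state $\omega$ we set $\norm{X}_\omega=\omega(X^*X)^{1/2}$. Note that $\norm{YX}_\omega\le\norm Y\norm X_\omega$. Up to a sign, the part of the electric field which is lost by screening is
\begin{equation}\label{eq:E}
E_{x,i}=\nabla_i(Q*n)(x),\qquad Q=V-V^R.
\end{equation}

\begin{definition}[Admissible states]
A sequence of states $\omega_L$ on the tori $\T_L$ is admissible with exponent $\kappa\in(0,1]$ if for each $T>0$ there is $C_T$ such that
\begin{equation}\label{eq:adm}
\max_{x,i}\norm{\tau^L_t(E_{x,i})}_{\omega_L}\le C_TR^{-\kappa}\quad\text{for all }|t|\le T\text{ and }1\le R\le L.
\end{equation}
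\end{definition}

By the Gibbs state at inverse temperature $\beta\in(0,\infty)$ and density $\rho$ we mean the normalised restriction of $e^{-\beta H}$ to the sector with $\rho L^3$ particles. For $\beta=\infty$ we mean the normalised projection on the ground states of that sector. A quasi-free state is a gauge invariant state given by Wick's rule in terms of a one-particle density matrix $0\le\Gamma\le1$. Fermi seas and Fermi-Dirac states are examples.

\subsubsection{Main results}

Our first result is a Lieb-Robinson bound in operator norm. It involves no choice of state and no sign condition on $V$.

\begin{theorem}\label{thm:LR}
Let $d\ge1$ and assume that
\begin{equation}\label{eq:V}
|\nabla_i\nabla_kV(x)|\le J\jb{x}^{-d}\quad\text{for all }x\text{ and }1\le i,k\le d.
\end{equation}
Let $A$ and $B$ be observables on the balls of radius $\ell$ around $x$ and $y$, and let $r=\jb{x-y}$. Then for all $t\in\R$,
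\begin{equation}\label{eq:LR}
\norm{[\tau_t(A),B]}\le C\norm A\norm B\;r^{-d}\exp\left(C|t|\sqrt{\ln r}+Ct^2\right).
\end{equation}
The constant $C$ depends only on $d,\nu,\ell$ and $J$. In particular it does not depend on $\Lambda$ or on $u$.
\end{theorem}

\begin{remark}
Condition \eqref{eq:V} holds for $V(x)=|x|^{-\alpha}$, with any finite value at the origin, as soon as $\alpha\ge d-2$. For interactions between densities the usual condition $\alpha>d$ is thus lowered by two powers, and the Coulomb endpoint is included. By \eqref{eq:LR}, a local signal needs a time at least $c\sqrt{\ln r}$ to cover a large distance $r$, whatever the size of the system. We do not know whether this time is optimal.
\end{remark}

\begin{remark}\label{rem:example}
The power $r^{-d}$ cannot be improved. Take $H_0=0$, $A=c^*_{x,1}c_{x+e_1,1}$ and $B=c^*_{y,1}c_{y+e_1,1}$ on disjoint bonds. Then $\tau_t(A)=e^{it\Phi}A$ with $\Phi$ an affine function of the occupation numbers, and $\norm{[\tau_t(A),B]}=|1-e^{itv}|$ with $v=\nabla_1\nabla_1V(x-y-e_1)$.
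\end{remark}

By Young's inequality, the right-hand side of \eqref{eq:LR} is at most $C\norm A\norm B(r^{-d})^{1/2}e^{Ct^2}$. Up to a logarithmic factor, this is the form of the estimate of \cite{HM} for bounded densities, with $r^{-d}$ in the role of the initial Wasserstein distance. The gain of a square root from second-order equations also appears in \cite{MPPT} for classical anharmonic lattices, and in \cite{LP,Iac,CISS} for the Vlasov-Poisson system. For that system, the moment condition for uniqueness to which it leads was recently shown to be sharp \cite{HWX}.

\medskip

We turn to the periodic Coulomb system. In the spirit of Dobrushin's treatment of mean-field limits \cite{Dob}, we obtain the limit from a stability estimate that is uniform in the size of the system.

\begin{theorem}\label{thm:limit}
Let $(\omega_L)$ be admissible with exponent $\kappa$.
\begin{itemize}
\item[(i)] For all local $A,B$ and $T>0$ there is $C$ such that, for $L$ large, $1\le R\le L$ and $|t|\le T$,
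\begin{equation}\label{eq:stab}
\norm{(\tau^L_t(A)-\tau^{R,L}_t(A))B}_{\omega_L}\le CR^{-\kappa}\exp\left(C\sqrt{\ln R}\right).
\end{equation}
\item[(ii)] Assume that $\omega_L(A)\to\omega(A)$ for all local $A$, and let $(\mathcal H,\pi,\Omega)$ be the GNS representation of $\omega$. Then for all $A\in\A$ and $t\in\R$ the strong limit
\begin{equation*}
\tau^\infty_t(A)=\lim_{R\to\infty}\pi(\tau^{R,\infty}_t(A))
\end{equation*}
exists, and $\tau_t^\infty:\A\to\pi(\A)''$ is a $*$-homomorphism. For all local $A_1,\dots,A_k$ and all times $t_1,\dots,t_k$,
\begin{equation}\label{eq:corr}
\lim_{L\to\infty}\omega_L\left(\tau^L_{t_1}(A_1)\cdots\tau^L_{t_k}(A_k)\right)=\left\langle\Omega,\tau^\infty_{t_1}(A_1)\cdots\tau^\infty_{t_k}(A_k)\Omega\right\rangle.
\end{equation}
\item[(iii)] If moreover the $\omega_L$ are Gibbs states at a fixed $\beta\in(0,\infty]$, then $\tau_t^\infty(A)=U_t\pi(A)U_t^*$ for a strongly continuous unitary group $U_t$ which fixes $\Omega$. This defines a group of automorphisms of $\pi(\A)''$, for which $\Omega$ is a $\beta$-KMS state, or a ground state if $\beta=\infty$.
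\end{itemize}
\end{theorem}

\begin{remark}
The assumption in (ii) always holds along a subsequence. It concerns time zero only, and it serves to select a phase. The limiting dynamics depends only on $\omega$.
\end{remark}

\begin{remark}
The strong limit cannot be replaced by a limit in norm. In the example of Remark \ref{rem:example} we have $\tau_t^{R,\infty}(A)=e^{it\Phi^R}A$. For $R'>R\gg1$ the coefficients of the $n_x$ in $\Phi^{R'}-\Phi^R$ are uniformly small, while the sum of their moduli diverges as $R'\to\infty$. So for $t\neq0$ the norm of $\tau_t^{R',\infty}(A)-\tau_t^{R,\infty}(A)$ comes close to $2$.
\end{remark}

It remains to find admissible states. No smallness of the charge, high temperature or clustering is needed.

\begin{proposition}\label{prop:adm}
\begin{itemize}
\item[(i)] Let $\beta\in(0,\infty]$. The Gibbs states at inverse temperature $\beta$, with densities in a compact subset of $(0,\nu)$, are admissible with exponent $1$.
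\item[(ii)] Any sequence of translation invariant quasi-free states is admissible with every exponent $\kappa<1/2$.
\end{itemize}
In particular, Theorem \ref{thm:limit} applies to these states.
\end{proposition}

Our arguments use the boundedness of the hopping terms, and they do not cover electrons in the continuum.

\medskip

The paper is organised as follows. In Section \ref{sec:2} we estimate the convolution powers of $\jb x^{-d}$, write the Heisenberg equations as a second-order system, and deduce Theorem \ref{thm:LR}. In Section \ref{sec:3} we use the same system to compare the Coulomb and Yukawa evolutions, and we prove Theorem \ref{thm:limit}. Section \ref{sec:4} contains the proof of Proposition \ref{prop:adm}. We write all estimates for $t\ge0$, negative times being handled in the same way. The constant $C$ may change from line to line, and never depends on $\Lambda$ or $R$.

\section{Proof of Theorem \ref{thm:LR}}\label{sec:2}

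\subsection{An estimate for the dipole kernel}
Let $K(x)=\jb x^{-d}$ on $\Z^d$ or on $\T_L$. Although $K$ is not summable on $\Z^d$, its convolution powers are finite.

\begin{lemma}\label{lem:conv}
There is $C=C(d)$ such that for all $n\ge0$ and all $x$,
\begin{equation*}
K^{*(n+1)}(x)\le C^{n+1}\left(n+1+\ln\jb x\right)^nK(x).
\end{equation*}
\end{lemma}

\begin{proof}
The left-hand side is the sum of $\prod_{i=0}^n\jb{y_i}^{-d}$ over $y_0+\dots+y_n=x$. At the price of a factor $n+1$, we may restrict the sum to the terms where $y_0$ is a longest step. Then $\jb{y_0}\ge\jb x/(n+1)$. Set $\varepsilon=(n+1+\ln\jb x)^{-1}$, so that $n\varepsilon\le1\le d$ and $\jb x^{n\varepsilon}\le e^n$. We have
\begin{equation*}
\jb{y_0}^{-d}\le\jb{y_0}^{-d+n\varepsilon}\prod_{i=1}^n\jb{y_i}^{-\varepsilon}\le(n+1)^de^n\jb x^{-d}\prod_{i=1}^n\jb{y_i}^{-\varepsilon}.
\end{equation*}
We now sum freely over $y_1,\dots,y_n$, using $\sum_y\jb y^{-d-\varepsilon}\le C/\varepsilon$.
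\end{proof}

\subsection{Second-order formulation of the Heisenberg equations}\label{subsec:second}

We call an observable $h$ on $X$ \emph{elementary}, with transfer $m:X\to\Z$, if $[n_x,h]=m(x)h$ for all $x\in X$. We extend $m$ by zero. For any function $F$ of the occupation numbers $n=(n_x)$ we then have
\begin{equation}\label{eq:shift}
F(n)\,h=h\,F(n+m).
\end{equation}
Any observable $A$ on $X$ is a sum of at most $(2\nu+1)^{|X|}$ elementary ones of norm at most $\norm A$. These are the Fourier coefficients of the map $f\mapsto e^{if\cdot n}Ae^{-if\cdot n}$ on $(\R/2\pi\Z)^X$, where $f\cdot n=\sum_xf(x)n_x$. Their transfers satisfy $|m|\le\nu$ and $\sum_xm(x)=0$. Hence, if $X$ lies in a ball of radius $\ell$, each $m$ is a sum of at most $C$ dipoles $\pm(\delta_{x+e_i}-\delta_x)$ located in that ball.

Decomposing each $b_z/2$ in this way, we write
\begin{equation*}
H_0=\sum_jg_j(h_j+h_j^*),
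\end{equation*}
where $g_j=1$, $\norm{h_j}\le C$, and $h_j$ is elementary with transfer $m_j$ on the ball of radius $\ell$ around a site $z_j$. Each site carries at most $C$ indices. To follow a further elementary observable $A$ with $\norm A\le1$ on such a ball, we add it to the list as $h_0=A$, with $g_0=0$. We write $k\sim j$ if $|z_k-z_j|\le2\ell$.

By \eqref{eq:shift} we have $[W,h_j]=\Phi_jh_j$, where
\begin{equation}\label{eq:Phi}
\Phi_j=W(n)-W(n-m_j)=(V*m_j)\cdot n+\text{a real constant}.
\end{equation}
The self-adjoint operator $\Phi_j$ commutes with $W$, and
\begin{equation*}
[\Phi_j,h_k]=v_{jk}h_k,\qquad v_{jk}=\sum_{x,y}m_j(x)V(x-y)m_k(y).
\end{equation*}
Since both transfers are sums of dipoles, $v_{jk}$ is a sum of at most $C$ second differences of $V$, taken at bounded distance from $z_j-z_k$. Under \eqref{eq:V} this gives
\begin{equation}\label{eq:vjk}
|v_{jk}|\le CK(z_j-z_k).
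\end{equation}

For later use we insert real phases $\theta=(\theta_j)$. Let $H(\theta)$ be obtained from $H$ by replacing $h_j$ with $e^{i\theta_j}h_j$. Let $a_j(t)$ and $\Phi_j(t)$ be the Heisenberg evolutions under $H(\theta)$ of $e^{i\theta_j}h_j$ and $\Phi_j$. They solve the closed system
\begin{equation}\label{eq:char}
\begin{cases}
\displaystyle\dot a_j=i\Phi_ja_j+i[G_j,a_j],\qquad G_j=\sum_{k\sim j}g_k(a_k+a_k^*),\\[4pt]
\displaystyle\dot\Phi_j=-i\sum_kg_kv_{jk}(a_k-a_k^*).
\end{cases}
\end{equation}
This plays the role of the characteristic system in \cite{HM}. The norm of $\Phi_j$ may grow with the volume, but it does not appear in the linearised estimates.

\begin{lemma}\label{lem:lin}
Let $\delta$ be either the commutator with a fixed self-adjoint operator, or one of the derivatives $\partial_k=\partial/\partial\theta_k$. Then
\begin{align}
\norm{\delta a_j(t)}&\le\norm{\delta a_j(0)}+C\int_0^t\Big(\norm{\delta\Phi_j(s)}+\sum_{k\sim j}\norm{\delta a_k(s)}\Big)ds,\label{eq:lin1}\\
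\norm{\delta\Phi_j(t)}&\le\norm{\delta\Phi_j(0)}+2\int_0^t\sum_k|v_{jk}|\,\norm{\delta a_k(s)}\,ds.\label{eq:lin2}
\end{align}
\end{lemma}

\begin{proof}
In both cases $\delta$ obeys the Leibniz rule and $\norm{\delta(X^*)}=\norm{\delta X}$. So \eqref{eq:lin2} follows from the second line of \eqref{eq:char}. The first line gives
\begin{equation}\label{eq:da}
\frac{d}{dt}\delta a_j=i(\Phi_j+G_j)\,\delta a_j-i\,(\delta a_j)G_j+S_j,\qquad S_j=i(\delta\Phi_j)a_j+i[\delta G_j,a_j].
\end{equation}
As $\Phi_j+G_j$ and $G_j$ are self-adjoint, the first two terms generate multiplication by unitaries on the left and on the right. Duhamel's formula yields $\norm{\delta a_j(t)}\le\norm{\delta a_j(0)}+\int_0^t\norm{S_j}\,ds$, and $\norm{a_j}\le C$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:LR} completed}
We may assume that $y=0$, that $A=h_0$ is elementary with $z_0=x$, that $B$ is self-adjoint, and that both have norm at most $1$. We apply Lemma \ref{lem:lin} with $\theta=0$ and $\delta=[B,\cdot\,]$. Initially $\delta h_j=0$ unless $|z_j|\le2\ell$. Decomposing $B$ into elementary observables, we find as in \eqref{eq:vjk} that $\norm{\delta\Phi_j(0)}\le CK(z_j)$.

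Let $\mathcal X(t,z)$ be the maximum of $\norm{\delta a_j(t)}$ over the indices with $z_j=z$, and zero if there are none. Let $\chi$ be the indicator function of $\{|z|\le2\ell\}$. Inserting \eqref{eq:lin2} in \eqref{eq:lin1}, we obtain
\begin{equation}\label{eq:volterra}
\mathcal X(t)\le C(1+t)K+C\int_0^t\chi*\mathcal X(s)\,ds+C\int_0^t\int_0^sK*\mathcal X(s')\,ds'\,ds.
\end{equation}
We iterate this inequality. The remainder tends to zero because $\Lambda$ is finite. Collecting the terms with $q$ single and $n$ double integrals,
\begin{equation*}
\mathcal X(t)\le C(1+t)\sum_{q,n\ge0}\binom{q+n}{n}C^{q+n}\frac{t^{q+2n}}{(q+2n)!}\,\chi^{*q}*K^{*(n+1)}.
\end{equation*}
We have $\chi*K\le CK$, $\binom{q+n}n\le2^{q+n}$ and $(q+2n)!\ge q!\,(2n)!$. So Lemma \ref{lem:conv} gives
\begin{equation}\label{eq:series}
\mathcal X(t,x)\le Ce^{Ct}\,r^{-d}\sum_{n\ge0}\frac{(Ct)^{2n}}{(2n)!}(n+1+\ln r)^n.
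\end{equation}
Finally $(n+1+\ln r)^n\le2^n(n+1)^n+2^n(\ln r)^n$, and $(n+1)^n\le e^nn!\le e^n(2n)!/n!$. The series is therefore at most $\exp(Ct^2)+\exp(Ct\sqrt{\ln r})$, which proves \eqref{eq:LR}.\qed

\begin{remark}
If the last term of \eqref{eq:volterra} had a single time integral, $(2n)!$ would be replaced by $n!$ in \eqref{eq:series}, and the series would diverge after a finite time.
\end{remark}

\section{Proof of Theorem \ref{thm:limit}}\label{sec:3}

From now on we consider the periodic Coulomb system. When $L$ is fixed we write $\tau_t$ and $\tau^R_t$ for $\tau_t^L$ and $\tau^{R,L}_t$. We set
\begin{equation*}
\lambda=\sqrt{1+\ln R}.
\end{equation*}

\subsection{Estimates for the Coulomb and Yukawa kernels}
We write $\nabla^k$ for any product of $k$ difference operators. The following bounds are standard.

\begin{lemma}\label{lem:kernels}
For $1\le R\le L$ we have
\begin{gather}
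|\nabla^kV(x)|\le C\jb x^{-1-k},\quad k=0,1,2,\label{eq:k1}\\
\norm{\nabla V^R}_{\ell^1}\le CR,\qquad\norm{\nabla^2V^R}_{\ell^1}\le C\lambda^2,\label{eq:k2}\\
\norm{\nabla Q}_{\ell^2}^2\le CR^{-1},\qquad\norm{\nabla^2Q}^2_{\ell^2}\le CR^{-3},\qquad\norm{\nabla^2Q}_{\ell^\infty}\le CR^{-2}.\label{eq:k3}
\end{gather}
\end{lemma}

\begin{proof}
We split the symbols smoothly into pieces supported where $|p|$ is of order $1/M$, with $M=1,2,4,\dots$. For $V$, only the pieces with $M\le CL$ meet the dual lattice. For $V^R$ we stop at $M$ of order $R$, the last piece being supported in $|p|\le C/R$. In both cases the derivatives of order $q$ of a piece are bounded by $C_qM^{2+q}$. After integration by parts, the $k$-th differences of its kernel on $\Z^3$ are at most $CM^{-1-k}(1+|x|/M)^{-10}$. Since $M\le CL$, this bound survives periodisation. Summing over $M$ gives \eqref{eq:k1} and \eqref{eq:k2}.

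For $p\ne0$ we have
\begin{equation}\label{eq:Qhat}
\widehat Q(p)=\frac{4\pi R^{-2}}{e(p)(e(p)+R^{-2})}.
\end{equation}
Up to constants, the three quantities in \eqref{eq:k3} are bounded by $L^{-3}\sum_{p\ne0}$ of $e\widehat Q^2$, $e^2\widehat Q^2$ and $e\widehat Q$ respectively. We conclude by comparing these sums with integrals, using that $e(p)$ is comparable to $|p|^2$.
\end{proof}

\subsection{Comparison with the screened dynamics}
We first bound the sensitivity of the screened dynamics. We let $\gamma$ range over the Majorana operators $c_{x,\sigma}+c^*_{x,\sigma}$ and $i(c_{x,\sigma}-c^*_{x,\sigma})$.

\begin{lemma}\label{lem:sens}
Let $a_j(t)$ be defined as in Section \ref{subsec:second}, with $V^R$ in place of $V$. Then
\begin{gather}
\sup_j\sum_k\norm{\partial_ka_j(t)}+\sup_j\sum_{k,l}\norm{\partial_k\partial_la_j(t)}\le Ce^{C\lambda t},\label{eq:sens1}\\
\sup_j\sum_\gamma\norm{[\gamma,a_j(t)]}+\sup_\gamma\sum_j\norm{[\gamma,a_j(t)]}\le CRe^{C\lambda t}.\label{eq:sens2}
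\end{gather}
\end{lemma}

\begin{proof}
Let $\mathcal X(t)$ be one of the four quantities to be estimated, and let $\mathcal V(t)$ be the same quantity with $\Phi_j$ in place of $a_j$. By \eqref{eq:k2}, the row and column sums of $|v_{jk}|$ are at most $C\lambda^2$. For the three first-order quantities, summing the inequalities of Lemma \ref{lem:lin} gives
\begin{equation}\label{eq:XV}
\mathcal X(t)\le\mathcal X(0)+C\int_0^t(\mathcal V+\mathcal X)\,ds,\qquad\mathcal V(t)\le\mathcal V(0)+C\lambda^2\int_0^t\mathcal X\,ds.
\end{equation}
Gr\"onwall's lemma, applied to $\mathcal X+\mathcal V/\lambda$, yields
\begin{equation*}
\mathcal X(t)+\mathcal V(t)/\lambda\le(\mathcal X(0)+\mathcal V(0)/\lambda)\,e^{C\lambda t}.
\end{equation*}
In all cases $\mathcal X(0)\le C$. For $\delta=\partial_k$ we have $\mathcal V(0)=0$. For $\delta=[\gamma,\cdot\,]$ with $\gamma$ located at $x$, \eqref{eq:Phi} gives $\norm{[\gamma,\Phi_j(0)]}\le C|(V^R*m_j)(x)|$, so $\mathcal V(0)\le CR$ by \eqref{eq:k2}.

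The second derivative $\partial_k\partial_la_j$ solves \eqref{eq:da} with $\delta=\partial_k\partial_l$ and the additional source
\begin{equation*}
i\,\partial_k\Phi_j\,\partial_la_j+i\,\partial_l\Phi_j\,\partial_ka_j+i[\partial_kG_j,\partial_la_j]+i[\partial_lG_j,\partial_ka_j].
\end{equation*}
By the first-order bounds, the sum over $k,l$ of the norms of these sources is at most $C\lambda e^{C\lambda t}$. The equation for $\Phi_j$ is linear. Hence \eqref{eq:XV} holds with $\mathcal V(0)=0$ and an extra term $Ce^{C\lambda t}$ in the first inequality, and we conclude as before.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $\omega$ be any state, $A$ an observable on a ball of radius $\ell$ and $B$ any operator, with $\norm A,\norm B\le1$. Then
\begin{equation*}
\norm{(\tau_t(A)-\tau^R_t(A))B}_\omega\le C\int_0^te^{C\lambda(t-s)}\Big(\max_{x,i}\norm{\tau_s(E_{x,i})B}_\omega+R^{-2}\Big)ds.
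\end{equation*}
\end{lemma}

\begin{proof}
We may assume that $A=h_0$ is elementary. The two Hamiltonians differ by $W_Q=\frac12\sum_{x,y}Q(x-y)n_xn_y$, so that
\begin{equation}\label{eq:duhamel}
\tau_t(A)-\tau_t^R(A)=\int_0^t\tau_s\left(i[W_Q,A']\right)ds,\qquad A'=\tau^R_{t-s}(A).
\end{equation}
Moving the occupation numbers to the right, we get
\begin{equation*}
[W_Q,A']=\sum_x[n_x,A']\,(Q*n)(x)+\frac12\sum_{x,y}Q(x-y)[n_x,[n_y,A']].
\end{equation*}
For real $f$, conjugation by $e^{if\cdot n}$ leaves the Yukawa energy unchanged and multiplies $h_k$ by $e^{if\cdot m_k}$. Thus $e^{if\cdot n}A'e^{-if\cdot n}$ is the operator $a_0(t-s)$ of Lemma \ref{lem:sens}, evaluated at $\theta_k=f\cdot m_k$. Differentiating at $f=0$ gives
\begin{equation*}
i[n_x,A']=\sum_km_k(x)\,\partial_ka_0,\qquad[n_x,[n_y,A']]=-\sum_{k,l}m_k(x)m_l(y)\,\partial_k\partial_la_0,
\end{equation*}
and therefore
\begin{equation*}
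i[W_Q,A']=\sum_k(\partial_ka_0)\;m_k\cdot(Q*n)-\frac i2\sum_{k,l}\big(m_k\cdot(Q*m_l)\big)\,\partial_k\partial_la_0.
\end{equation*}
The operator $m_k\cdot(Q*n)$ is a sum of at most $C$ terms $\pm E_{x,i}$, and $|m_k\cdot(Q*m_l)|\le CR^{-2}$ by \eqref{eq:k3}. We insert this in \eqref{eq:duhamel}, multiply by $B$ on the right, and use \eqref{eq:sens1}.
\end{proof}

We will also need the equation of motion of the field \eqref{eq:E}. As in \eqref{eq:char},
\begin{equation}\label{eq:ampere}
\tau_t(E_{x,i})=E_{x,i}+\int_0^t\tau_s(I_{x,i})\,ds,\qquad I_{x,i}=-i\sum_kw_k(x)(h_k-h_k^*),
\end{equation}
where the sum runs over the terms of $H_0$ and $w_k=\nabla_iQ*m_k$. By \eqref{eq:k3},
\begin{equation}\label{eq:w}
\sum_k|w_k(x)|^2\le CR^{-3}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:limit} completed}

\emph{Part (i).} We enlarge $\ell$ so that $A$ and $B$ are observables on balls of radius $\ell$, and we normalise them. Decomposing $B$ into elementary observables and using \eqref{eq:k3}, we have $\norm{[E_{x,i},B]}\le CR^{-2}$. By \eqref{eq:k1}, Theorem \ref{thm:LR} applies to $\tau_t$, and it shows that $\sum_k\norm{[\tau_s(h_k-h_k^*),B]}^2\le C$ for $s\le T$. So \eqref{eq:ampere}, \eqref{eq:w} and the Cauchy-Schwarz inequality give $\norm{[\tau_s(E_{x,i}),B]}\le CR^{-3/2}$. With \eqref{eq:adm} we obtain
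\begin{equation*}
\norm{\tau_s(E_{x,i})B}_{\omega_L}\le\norm{\tau_s(E_{x,i})}_{\omega_L}+CR^{-3/2}\le CR^{-\kappa},
\end{equation*}
and \eqref{eq:stab} follows from Lemma \ref{lem:compare}.

\medskip

\emph{Part (ii).} We identify $\T_L$ with a cube centred at the origin of $\Z^3$. For fixed $R$ and local $A$,
\begin{equation}\label{eq:yukawa}
\norm{\tau^{R,L}_t(A)-\tau_t^{R,\infty}(A)}\to0\quad\text{as }L\to\infty.
\end{equation}
Indeed, the Yukawa evolution on the cube with free boundary conditions converges in norm to $\tau_t^{R,\infty}$, and it satisfies a Lieb-Robinson bound with exponential decay in space \cite{NSY}. The periodic and free Hamiltonians differ by $O(L^6)$ bounded terms. Each of them is either exponentially small in $L$ or supported at distance at least $L/4$ from the origin. So \eqref{eq:yukawa} follows from Duhamel's formula.

We use \eqref{eq:stab} for two ranges $R\le R'$ and let $L\to\infty$. For local $A,B$ and $|t|\le T$ this gives
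\begin{equation}\label{eq:cauchy}
\norm{\pi(\tau_t^{R,\infty}(A)-\tau_t^{R',\infty}(A))\pi(B)\Omega}\le CR^{-\kappa/2}.
\end{equation}
The vectors $\pi(B)\Omega$ are dense in $\mathcal H$, the local observables are dense in $\A$, and the maps $\pi\circ\tau_t^{R,\infty}$ are contractive $*$-homomorphisms. Hence the strong limit exists on $\A$ and is a $*$-homomorphism into $\pi(\A)''$.

Let $X^L=\tau^L_{t_1}(A_1)\cdots\tau^L_{t_k}(A_k)$, and let $X^{R,L}$ be the same product for $\tau^{R,L}$. In view of \eqref{eq:yukawa} and of the strong convergence, \eqref{eq:corr} will follow from
\begin{equation}\label{eq:induction}
\lim_{R\to\infty}\limsup_{L\to\infty}\norm{X^L-X^{R,L}}_{\omega_L}=0.
\end{equation}
We argue by induction on $k$, the empty product being trivial. Assume \eqref{eq:induction} for a given product, and let $\varepsilon>0$. By \eqref{eq:induction} and \eqref{eq:yukawa} there is a local $B$ with $\limsup_L\norm{X^L-B}_{\omega_L}\le\varepsilon$. Then $\limsup_L\norm{X^{R,L}-B}_{\omega_L}\le2\varepsilon$ for large $R$. For a further local $A$ we deduce
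\begin{align*}
\limsup_L\norm{\tau^L_t(A)X^L&-\tau^{R,L}_t(A)X^{R,L}}_{\omega_L}\\
&\le\limsup_L\norm{(\tau_t^L(A)-\tau_t^{R,L}(A))B}_{\omega_L}+3\varepsilon\norm A.
\end{align*}
We let $R\to\infty$ using (i), and then $\varepsilon\to0$.

\medskip

\emph{Part (iii).} The states $\omega_L$ are invariant under $\tau_t^L$. By \eqref{eq:corr}, the map $U_t\pi(A)\Omega=\tau_t^\infty(A)\Omega$ therefore extends to an isometry of $\mathcal H$ which fixes $\Omega$. For the same reason, if $A$ and $B$ are local,
\begin{equation*}
\norm{U_{s+t}\pi(A)\Omega-U_s\pi(B)\Omega}=\norm{U_t\pi(A)\Omega-\pi(B)\Omega}.
\end{equation*}
Letting $\pi(B)\Omega$ tend to $U_t\pi(A)\Omega$, we find $U_{s+t}=U_sU_t$. As $U_0=1$, this is a unitary group. It is strongly continuous because \eqref{eq:cauchy} is uniform on bounded time intervals. Since $\tau_t^\infty$ is multiplicative, $U_t\pi(A)=\tau_t^\infty(A)U_t$. So conjugation by $U_t$ maps $\pi(\A)''$ into itself for every $t\in\R$, and hence onto itself.

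For $\beta<\infty$, the KMS condition is equivalent to the identity
\begin{equation*}
\int_\R f(t)\,\omega(A\tau_t(B))\,dt=\int_\R f(t+i\beta)\,\omega(\tau_t(B)A)\,dt
\end{equation*}
for all $A,B$ and all $f$ with $\widehat f\in C_c^\infty(\R)$ \cite[Prop.~5.3.12]{BR}. This holds for $(\omega_L,\tau^L)$, and for local $A,B$ it passes to the limit by \eqref{eq:corr} and dominated convergence. The limiting correlations are $\langle\pi(A)^*\Omega,U_t\pi(B)\Omega\rangle$ and $\langle U_t\pi(B)^*\Omega,\pi(A)\Omega\rangle$, so the identity extends to $\pi(\A)''$ by strong-$*$ density. For $\beta=\infty$, the functions $t\mapsto\omega_L(A^*\tau_t^L(A))$ contain only non-negative frequencies. The same is true of their bounded pointwise limit, so the generator of $U_t$ is non-negative.\qed

\section{Proof of Proposition \ref{prop:adm}}\label{sec:4}

We begin with Gibbs states, for which we bound the electrostatic potential $\varphi=V*n$ itself. The idea is that a particle sitting at a high potential could lower the energy by moving elsewhere. For classical Coulomb gases, arguments that combine the displacement of one particle with the maximum principle go back to Lieb; see \cite{LRY,Thoma}.

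\begin{lemma}\label{lem:potential}
The Gibbs states of Proposition \ref{prop:adm}(i) satisfy $\omega(|\varphi_0|^3)\le C$, uniformly in $L$.
\end{lemma}

\begin{proof}
We use a weak form of the energy-entropy inequality \cite[Thm.~5.3.15]{BR}: for every observable $X$ on $\T_L$,
\begin{equation}\label{eq:EE}
\omega(X^*[H,X])\ge-\beta^{-1}\omega(XX^*).
\end{equation}
This is clear for $\beta=\infty$. For $\beta<\infty$, write the left-hand side in an eigenbasis of $H$, with Gibbs weights $p_a$, as $\beta^{-1}\sum_{a,b}p_a\ln(p_a/p_b)|X_{ba}|^2$, and use $p_a\ln(p_a/p_b)\ge-p_b$.

Let $x\neq0$. We choose $X=YF$, where $Y=c^*_{x,\sigma}c_{0,\sigma'}$ and $F=\max(\varphi_0,0)$. The projection $\Pi=Y^*Y$ commutes with all the occupation numbers. By \eqref{eq:shift} and the boundedness of $V$,
\begin{equation*}
XX^*\le(F+C)^2,\qquad X^*[W,X]=\Pi F^2\left(\varphi_x-\varphi_0+V(0)-V(x)\right).
\end{equation*}
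Next, we have
\begin{equation*}
X^*[H_0,X]=FY^*[H_0,Y]F+\sum_zF\Pi[b_z,F].
\end{equation*}
Since $\norm{[H_0,Y]}\le C$, the first term contributes at most $C\omega(F^2)$. For the others, we decompose $b_z$ into elementary observables. Each of them shifts $\varphi_0$ by at most $C\jb z^{-2}$, by \eqref{eq:k1}. As $F$ is a Lipschitz function of $\varphi_0$, \eqref{eq:shift} gives
\begin{equation*}
\norm{[b_z,F]}\le C,\qquad\norm{[F,[b_z,F]]}\le C\jb z^{-4}.
\end{equation*}
The boundedly many sites $z$ within distance $\ell$ of $0$ or $x$ thus contribute at most $C\omega(F^2)^{1/2}$. For all other $z$, the projection $\Pi$ commutes with $b_z$, so that
\begin{equation*}
\operatorname{Re}\omega(F\Pi[b_z,F])=\tfrac12\,\omega(\Pi[F,[b_z,F]]),
\end{equation*}
and the sum of these terms is bounded. Hence \eqref{eq:EE} yields
\begin{equation}\label{eq:move}
\omega\left(\Pi F^2(\varphi_0-\varphi_x)\right)\le C\left(1+\omega(F^2)\right).
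\end{equation}

The sum of $\Pi$ over $\sigma,\sigma'$ is $n_0(\nu-n_x)$. Moreover $\sum_x\varphi_x=0$ and $\sum_xn_x\varphi_x=2W\ge0$, so
\begin{equation*}
L^{-3}\sum_{x\ne0}(\nu-n_x)(\varphi_0-\varphi_x)\ge(\nu-\rho)\varphi_0.
\end{equation*}
Averaging \eqref{eq:move} over $x$, we obtain $(\nu-\rho)\,\omega(n_0F^3)\le C(1+\omega(F^2))$.

On the other hand $-\Delta\varphi=4\pi(n-\rho)$. Summation by parts gives
\begin{equation*}
\sum_x\max(\varphi_x,0)^3(n_x-\rho)\ge0,
\end{equation*}
because $s\mapsto\max(s,0)^3$ is non-decreasing. By translation invariance, $\rho\,\omega(F^3)\le\omega(n_0F^3)$. Therefore $\omega(F^3)\le C(1+\omega(F^2))$, and $\omega(F^3)\le C$ by H\"older's inequality.

Finally, the particle-hole transformation $c\leftrightarrow c^*$ preserves $W$ and the assumptions on $H_0$. It changes $\rho$ into $\nu-\rho$ and $\varphi$ into $-\varphi$. This gives the same bound for the negative part of $\varphi_0$.
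\end{proof}

For quasi-free states we use the following fermionic version of the Gaussian Poincar\'e inequality.

\begin{lemma}\label{lem:poincare}
If $\omega$ is quasi-free and $X$ is an observable, then
\begin{equation*}
\norm{X-\omega(X)}_\omega^2\le\sum_\gamma\norm{[\gamma,X]}^2.
\end{equation*}
\end{lemma}

\begin{proof}
Let $c_\mu$ be modes which diagonalise $\Gamma$, with eigenvalues $f_\mu\in[0,1]$. Following Araki and Wyss \cite{AW}, we represent $\omega$ by the vacuum $\Omega_0$ of two families of fermions $\xi_\mu,\eta_\mu$, setting $c_\mu=\sqrt{1-f_\mu}\,\xi_\mu+\sqrt{f_\mu}\,\eta_\mu^*$. The operators $\sqrt{f_\mu}\,\xi_\mu-\sqrt{1-f_\mu}\,\eta_\mu^*$ and their adjoints anticommute with all the $c$ and $c^*$, so they commute with $X$. Hence
\begin{equation*}
[\xi_\mu,X]=\sqrt{1-f_\mu}\,[c_\mu,X],\qquad[\eta_\mu,X]=\sqrt{f_\mu}\,[c_\mu^*,X].
\end{equation*}
The number operator is at least $1$ on the orthogonal complement of $\Omega_0$. Therefore
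\begin{align*}
\norm{X-\omega(X)}_\omega^2&\le\sum_\mu\left(\norm{\xi_\mu X\Omega_0}^2+\norm{\eta_\mu X\Omega_0}^2\right)\\
&\le\sum_\mu\left(\norm{[c_\mu,X]\Omega_0}^2+\norm{[c_\mu^*,X]\Omega_0}^2\right).
\end{align*}
The last sum does not depend on the orthonormal basis of modes. In the position basis it equals $\frac12\sum_\gamma\norm{[\gamma,X]\Omega_0}^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:adm}]
(i) By \eqref{eq:Qhat}, the field $E_{\cdot,i}$ is obtained from $\varphi$ by a Fourier multiplier of modulus at most
\begin{equation*}
\frac{\sqrt{e(p)}\,R^{-2}}{e(p)+R^{-2}}\le\frac1{2R}.
\end{equation*}
By Plancherel's identity, translation invariance and Lemma \ref{lem:potential}, we get $\norm{E_{x,i}}_\omega\le\norm{\varphi_0}_\omega/(2R)\le C/R$. Since $\omega$ is stationary, this is \eqref{eq:adm} with $\kappa=1$.

\medskip

(ii) Let $\omega$ be quasi-free and translation invariant. We set
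\begin{equation*}
\mathcal E(t)=\max_{x,i}\norm{\tau_t(E_{x,i})}_\omega,\qquad\mathcal D(t)=\max_k\norm{(\tau_t-\tau_t^R)(h_k-h_k^*)}_\omega,
\end{equation*}
and we estimate the three terms of the following form of \eqref{eq:ampere}:
\begin{equation*}
\tau_t(E_{x,i})=E_{x,i}+\int_0^t\tau_s^R(I_{x,i})\,ds+\int_0^t(\tau_s-\tau_s^R)(I_{x,i})\,ds.
\end{equation*}

The sums over $x$ of $E_{x,i}$ and of $I_{x,i}$ vanish. By translation invariance, $E_{x,i}$ and $\tau_s^R(I_{x,i})$ therefore have mean zero. Lemma \ref{lem:poincare} and \eqref{eq:k3} give
\begin{equation*}
\norm{E_{x,i}}_\omega^2\le C\norm{\nabla Q}_{\ell^2}^2\le CR^{-1}.
\end{equation*}
Similarly, by Lemma \ref{lem:poincare}, Schur's test, \eqref{eq:sens2} and \eqref{eq:w},
\begin{equation*}
\norm{\tau_s^R(I_{x,i})}_\omega^2\le4\sum_\gamma\Big(\sum_k|w_k(x)|\,\norm{[\gamma,\tau_s^R(h_k)]}\Big)^2\le CR^2e^{C\lambda s}R^{-3}.
\end{equation*}
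For the last term, note that the $h_k$ form boundedly many families of translates. So $x\mapsto(\tau_s-\tau_s^R)(I_{x,i})$ is a sum of boundedly many convolutions, with kernels $\nabla_iQ*m$, of functions whose values have $\norm\cdot_\omega$ at most $\mathcal D(s)$. As $m$ is a sum of dipoles, the symbols of these kernels vanish at $p=0$ and are bounded elsewhere by $Ce(p)\widehat Q(p)\le C$. Plancherel's identity holds for the Hilbertian seminorm $\norm\cdot_\omega$, and with translation invariance it gives
\begin{equation*}
\norm{(\tau_s-\tau_s^R)(I_{x,i})}_\omega^2=L^{-3}\sum_y\norm{(\tau_s-\tau_s^R)(I_{y,i})}_\omega^2\le C\mathcal D(s)^2.
\end{equation*}

We combine these bounds, and we apply Lemma \ref{lem:compare} with $B=1$. For some constant $C_1\ge1$ we obtain
\begin{align*}
\mathcal E(t)&\le CR^{-1/2}e^{C_1\lambda t}+C\int_0^t\mathcal D(s)\,ds,\\
\mathcal D(t)&\le C\int_0^te^{C_1\lambda(t-s)}\left(\mathcal E(s)+R^{-2}\right)ds.
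\end{align*}
Gr\"onwall's lemma for $e^{-C_1\lambda t}(\mathcal E+\mathcal D)$ now yields
\begin{equation*}
\mathcal E(t)\le CR^{-1/2}\exp\left(Ct\sqrt{1+\ln R}\right).
\end{equation*}
For every $T>0$ and $\kappa<1/2$, this is at most $C_TR^{-\kappa}$ on $[0,T]$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} H. Araki and W. Wyss, Representations of canonical anticommutation relations, \emph{Helv. Phys. Acta} 37 (1964).

\bibitem{BR} O. Bratteli and D. W. Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics 2}, 2nd ed., Springer, 1997.

\bibitem{CISS} G. Crippa, M. Inversi, C. Saffirio and G. Stefani, Existence and stability of weak solutions of the Vlasov-Poisson system in localized Yudovich spaces, arXiv:2306.00523.

\bibitem{Dob} R. L. Dobrushin, Vlasov equations, \emph{Funct. Anal. Appl.} 13 (1979).

\bibitem{DS} D. A. Dubin and G. L. Sewell, Time translations in the algebraic formulation of statistical mechanics, \emph{J. Math. Phys.} 11 (1970).

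\bibitem{EWMK} J. Eisert, M. van den Worm, S. R. Manmana and M. Kastner, Breakdown of quasilocality in long-range quantum lattice models, \emph{Phys. Rev. Lett.} 111 (2013).

\bibitem{FLS} J. Faupin, M. Lemm and I. M. Sigal, Maximal speed for macroscopic particle transport in the Bose-Hubbard model, \emph{Phys. Rev. Lett.} 128 (2022).

\bibitem{Guo} A. Y. Guo, M. C. Tran, A. M. Childs, A. V. Gorshkov and Z.-X. Gong, Signaling and scrambling with strongly long-range interactions, \emph{Phys. Rev. A} 102 (2020).

\bibitem{HK} M. B. Hastings and T. Koma, Spectral gap and exponential decay of correlations, \emph{Comm. Math. Phys.} 265 (2006).

\bibitem{HM} T. Holding and E. Miot, Uniqueness and stability for the Vlasov-Poisson system with spatial density in Orlicz spaces, \emph{Contemp. Math.} 710 (2018).

\bibitem{HWX} F. Huang, J. Wu and H. Xiong, Sharp nonuniqueness for the three-dimensional Vlasov-Poisson system, arXiv:2612.09784.

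\bibitem{Iac} M. Iacobelli, A new perspective on Wasserstein distances for kinetic problems, \emph{Arch. Ration. Mech. Anal.} 244 (2022).

\bibitem{KS} T. Kuwahara and K. Saito, Strictly linear light cones in long-range interacting systems of arbitrary dimensions, \emph{Phys. Rev. X} 10 (2020).

\bibitem{LP} D. Lazarovici and P. Pickl, A mean field limit for the Vlasov-Poisson system, \emph{Arch. Ration. Mech. Anal.} 225 (2017).

\bibitem{LW} M. Lemm and T. Wessel, Enhanced Lieb-Robinson bounds for commuting long-range interactions, preprint, 2024.

\bibitem{LL} E. H. Lieb and J. L. Lebowitz, The constitution of matter: existence of thermodynamics for systems composed of electrons and nuclei, \emph{Adv. Math.} 9 (1972).

\bibitem{LN} E. H. Lieb and H. Narnhofer, The thermodynamic limit for jellium, \emph{J. Stat. Phys.} 12 (1975).

\bibitem{LR} E. H. Lieb and D. W. Robinson, The finite group velocity of quantum spin systems, \emph{Comm. Math. Phys.} 28 (1972).

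\bibitem{LRY} E. H. Lieb, N. Rougerie and J. Yngvason, Local incompressibility estimates for the Laughlin phase, \emph{Comm. Math. Phys.} 365 (2019).

\bibitem{MPPT} C. Marchioro, A. Pellegrinotti, M. Pulvirenti and L. Triolo, Velocity of a perturbation in infinite lattice systems, \emph{J. Stat. Phys.} 19 (1978).

\bibitem{Miot} E. Miot, A uniqueness criterion for unbounded solutions to the Vlasov-Poisson system, \emph{Comm. Math. Phys.} 346 (2016).

\bibitem{MS} G. Morchio and F. Strocchi, Mathematical structures for long-range dynamics and symmetry breaking, \emph{J. Math. Phys.} 28 (1987).

\bibitem{NOS} B. Nachtergaele, Y. Ogata and R. Sims, Propagation of correlations in quantum lattice systems, \emph{J. Stat. Phys.} 124 (2006).

\bibitem{NSY} B. Nachtergaele, R. Sims and A. Young, Lieb-Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems, \emph{Contemp. Math.} 717 (2018).

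\bibitem{Rob} D. W. Robinson, Statistical mechanics of quantum spin systems II, \emph{Comm. Math. Phys.} 7 (1968).

\bibitem{SWK} D.-M. Storch, M. van den Worm and M. Kastner, Interplay of soundcone and supersonic propagation in lattice models with power law interactions, \emph{New J. Phys.} 17 (2015).

\bibitem{Thoma} E. Thoma, Overcrowding and separation estimates for the Coulomb gas, \emph{Comm. Pure Appl. Math.} 77 (2024).

\bibitem{Tran} M. C. Tran, A. Y. Guo, C. L. Baldwin, A. Ehrenberg, A. V. Gorshkov and A. Lucas, Lieb-Robinson light cone for power-law interactions, \emph{Phys. Rev. Lett.} 127 (2021).

\end{thebibliography}

\end{document}
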